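\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{namelesstheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\E{\mathcal E}
\def\Per{\mathcal P}
\def\Sieg{\mathfrak H}
\def\augteich{\widehat{\mathcal T}}
\def\DMC{\overline{\mathcal M}_{g,n}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}

\title[A Torelli theorem for the Deligne--Mumford compactification]{A Torelli theorem for the Deligne--Mumford compactification of the moduli space of curves}
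\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At the boundary of moduli space the Jacobian of a curve may degenerate, and its limit need not determine the stable curve. We show that a suitable factor of the Jacobian of a finite cover, taken with a level structure, has neither defect. Its periods map the whole augmented Teichm\"uller space into a Siegel space. They induce an isomorphism of the Deligne--Mumford compactification $\DMC$ onto a closed subvariety of an uncompactified Siegel modular variety.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a closed oriented surface $S$ of genus $g$ and a set $Z\subset S$ of $n$ points, with $3g-3+n>0$. Write $\mathcal T$ for the Teichm\"uller space of $(S,Z)$, $\augteich$ for the augmented Teichm\"uller space, and $\Mod(S,Z)$ for the pure mapping class group. J. Hubbard and S. Koch \cite{HK} gave the compact space $\augteich/\Mod(S,Z)$ an analytic structure, and identified it with the coarse moduli space $\DMC$ of P. Deligne and D. Mumford \cite{DM}.

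That structure is assembled from local charts. The open moduli space $\mathcal M_g$ also has a global description: by Torelli's theorem and its local form \cite{OS}, periods embed it in the moduli space of abelian varieties. At the boundary this description fails in two ways. When a nonseparating curve is pinched, the periods leave every compact set. When a separating curve is pinched, they forget the position of the node.

Is there a period map which describes all of $\DMC$? We prove that there is, and that its target does not need to be compactified.

\subsection{The statement}\label{statement}
Let $\pi=\pi_1(S-Z)$, and let $\E\subset\Aut(\pi)$ be the inverse image of $\Mod(S,Z)\subset\mathrm{Out}(\pi)$. An element of $\pi$ is \emph{simple} if it is nontrivial and freely homotopic to a simple closed curve. Loops around points of $Z$ count as simple. A \emph{level} is a finite quotient $G=\pi/\pi_G$ whose kernel is invariant under $\E$. We write $G'\geq G$ if $\pi_{G'}\subseteq\pi_G$. Something holds for \emph{all large levels} if it holds for all levels above some fixed one.

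A level defines a closed surface $S_G$, which is a Galois cover of $S$ unbranched outside $Z$. Call an irreducible complex representation of $G$ \emph{free} if no simple element fixes a nonzero vector in it. Let $e_G\in\Q[G]$ be the central idempotent which projects onto the free representations, and set
\[
H_G:=e_GH_1(S_G;\Q),\qquad \Lambda_G:=e_GH_1(S_G;\Z).
\]
The intersection form is symplectic on $H_G$, and $\E$ acts on $H_G$, preserving this form and the lattice $\Lambda_G$. Let $\Sieg_G$ be the Siegel space of compatible complex structures on $H_G\otimes\R$. A complex structure on $S$ lifts to $S_G$, so there is a period map $\Per_G:\mathcal T\to\Sieg_G$. Finally, define the congruence group
\[
\Theta_G:=\{\rho\in\Sp(\Lambda_G)\ :\ \rho\text{ agrees on }\Lambda_G/|G|^2\Lambda_G\text{ with an element of }\E\}.
\]

\begin{namelesstheorem}
For every level $G$, the period map extends to a continuous map $\Per_G:\augteich\to\Sieg_G$. For all large levels $G$, the induced map
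\[
\DMC\longrightarrow\Theta_G\backslash\Sieg_G
\]
is an isomorphism of analytic spaces onto a closed subvariety.
\end{namelesstheorem}

Thus $\DMC$ is the closure of $\mathcal M_{g,n}$ in a Siegel modular variety, and every stable pointed curve is determined by a polarized abelian variety with a level structure. The proof does not use the algebraic construction of $\DMC$. With the theorem of Baily and Borel \cite{BB}, it therefore shows again that $\DMC$ is projective, with Siegel modular forms as homogeneous coordinates. Further consequences are given in Corollary \ref{cor}.

\begin{remark}
The level is found by a Noetherian argument, and we have no bound for its size. The proof uses the congruence condition in the definition of $\Theta_G$. We do not know whether $\Theta_G$ can be replaced by $\Sp(\Lambda_G)$.
\end{remark}

\subsection{Outline}
In Section \ref{levels} we construct levels in which one involution is a power of every simple element; these supply free representations. In Section \ref{periods} we extend the period map to $\augteich$, and in Section \ref{local} we show that periods are local coordinates. The main difficulty is injectivity, since Prym maps are not injective in general. We do not use theta divisors. The argument runs as follows.
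\begin{itemize}
\item If two curves have the same periods at every level, then covers $D$ and $D'$ of their components map to one abelian variety $A$. We pull back the covers of $A$ by the difference map $D\times D'\to A$. The resulting surfaces carry Hodge classes with bounded norms and bounded denominators.
\item If the difference map is finite, these classes yield in the limit a nonzero compactly supported class on a Stein surface which annihilates every holomorphic $2$-form. This is impossible (Section \ref{tower}).
\item So the images of $D$ and $D'$ in $A$ are translates. This recovers the components, and the group action recovers the nodes and marked points (Section \ref{recover}).
\end{itemize}
The theorem is assembled in Section \ref{main}.

\subsection*{Period maps at the boundary: earlier work}
Mumford and Y. Namikawa \cite{Nam} extended the Torelli map to a morphism from $\overline{\mathcal M}_g$ to a toroidal compactification. L. Caporaso and F. Viviani \cite{CV} described its fibers, which can have positive dimension. A. Beauville \cite{Bea} showed that the Prym variety of a nodal double cover is an abelian variety when the involution fixes every node and its two branches. R. Donagi and R. Smith \cite{DS} studied the differential of this extension. For general admissible double covers the Prym map does not extend, even to toroidal compactifications \cite{FS}. E. Looijenga \cite{Loo} used the homology of covers to build smooth covers of $\overline{\mathcal M}_g$. The analytic approach to $\DMC$ goes back to L. Bers \cite{Bers}; see also \cite{HV}, and \cite{Wol} for an analytic proof of projectivity.

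Representations in which simple loops have no fixed vectors arose from a question in topology: is the homology of a cover spanned by lifts of simple closed curves? Following work of B. Farb and S. Hensel \cite{FH} and of T. Koberda and R. Santharoubane \cite{KS}, such representations were constructed by J. Malestein and A. Putman \cite{MP} for punctured surfaces, and by A. Klukowski \cite{Klu} for closed ones. Section \ref{levels} is an adaptation of their construction. P. Eyssidieux and L. Funar \cite{EF} used quantum representations, in which Dehn twists also have finite order, to study holomorphic convexity of covers of orbifold compactifications of $\mathcal M_{g,n}$. The passage to the limit in Section \ref{tower} is in the spirit of the treatment of cyclotomic integers with bounded conjugates by R. Dvornicich and U. Zannier \cite{DZ}.

\section{Levels}\label{levels}

The group $\E$ permutes the simple elements, with finitely many orbits. The set of free representations of a level is invariant under $\E$, under duality and under Galois conjugation. This is why $e_G$ is rational, self-adjoint and $\E$-invariant. Every subgroup of finite index in $\pi$ contains some $\pi_G$.

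\begin{definition}
A \emph{common involution} of a level $G$ is an element $z$ of order $2$ which is a power of the image of every simple element.
\end{definition}

A cyclic group has at most one involution. So $z$ is unique, fixed by $\E$, and central. A vector on which $z$ acts by $-1$ is called \emph{odd}, and a superscript $-$ denotes the odd part. An irreducible representation in which $z=-1$ is free, so $H_1(S_G;\Q)^-\subseteq H_G$.

\begin{example}
Let $S$ be a torus with one marked point. The quaternion group of order $8$ is a level. Nonseparating simple elements have order $4$ in it, and the loop around $Z$ maps to $-1$. So $-1$ is a common involution. The surface $S_G$ has genus $3$, and $H_G$ has dimension $4$. The period map is constant here \cite{HS}, so a common involution alone is not enough for our theorem.
\end{example}

\begin{proposition}\label{involution}
For every level $G$ there is a level $G'\geq G$ with a common involution which lies in the kernel of $G'\to G$.
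\end{proposition}

\begin{proof}
\noindent{\bf Step 1. Making simple loops visible in homology.}
Set $\Pi_0=\pi_G$, and let $\Pi_{i+1}$ be the kernel of $\Pi_i\to H_1(\Pi_i;\F_2)$. Suppose that $\delta\in\Pi_i-\Pi_{i+1}$. Since $H_1(\Pi_i;\Z)$ is torsion-free, some homomorphism $h:\Pi_i\to\Z$ takes an odd value on $\delta$. Then $h/2$ is an integer-valued homomorphism on $\Pi_{i+1}$ which takes an odd value on $\delta^2$. So $\delta^2\in\Pi_{i+1}-\Pi_{i+2}$.

Free groups and surface groups are residually finite $2$-groups, so $\bigcap\Pi_i=1$. The $\Pi_i$ are $\E$-invariant, and there are finitely many orbits of simple elements. Hence there is a $j$ such that every simple element has a power in $\Pi:=\Pi_j$ whose class in $V:=H_1(\Pi;\F_2)$ is nonzero.

\smallskip
\noindent{\bf Step 2. Powers of homology classes.}
Let $I\subset\F_2[\Pi]$ be the augmentation ideal. If $\Pi$ is free, the graded algebra $\bigoplus I^i/I^{i+1}$ is the tensor algebra of $V$. If $\Pi$ is a closed surface group, it is the quotient of the tensor algebra by $\omega=\sum(a_ib_i+b_ia_i)$, where $a_i,b_i$ is a symplectic basis \cite{Lab}. Let $q\geq|V|$ be a power of $2$. We claim that the elements $v^q\in I^q/I^{q+1}$, for $v\in V-\{0\}$, are linearly independent.

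Choose linear maps $f_1,f_2:V\to\overline\F_2$ such that
\begin{equation}\label{distinct}
f_1(v)f_2(v')\neq f_2(v)f_1(v')\quad\text{for all distinct }v,v'\in V-\{0\}.
\end{equation}
In the closed case we also require $\sum\bigl(f_1(a_i)f_2(b_i)+f_2(a_i)f_1(b_i)\bigr)=0$. This equation defines an irreducible quadric of rank $2\dim V\geq8$, while (\ref{distinct}) excludes finitely many quadrics of rank $4$. So the choice is possible.

The rule $v\mapsto f_1(v)T_1+f_2(v)T_2$ kills $\omega$, and so defines a homomorphism from the graded algebra to the free associative algebra $\overline\F_2\langle T_1,T_2\rangle$. In the image of $v^q$, the coefficient of $T_1^iT_2^{q-i}$ is $f_1(v)^if_2(v)^{q-i}$. The claim follows from (\ref{distinct}) and the Vandermonde determinant.

\smallskip
\noindent{\bf Step 3. The level.}
Let $\overline\Pi$ be the image of $\Pi$ in the finite ring $\F_2[\Pi]/I^{q+1}$. If $\delta\in\Pi$ has class $v$, then $\delta^q=1+v^q$ in this ring. By Step 2, the elements $1+v^q$ with $v\neq0$ form a basis of a central elementary abelian subgroup of $\overline\Pi$. Let $\pi_{G'}\subset\Pi$ be the inverse image of the subgroup of products of an even number of them. It is characteristic in $\Pi$, hence $\E$-invariant. All the $1+v^q$ with $v\ne0$ have the same image $z$ in $G'$, and $z$ has order $2$. By Step 1, $z$ is a common involution.
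\end{proof}

\section{The period map}\label{periods}

\subsection{Covers of stable curves}
Let $x\in\augteich$ be a marked stable curve $C$, whose marking collapses the multicurve $\Gamma$. Collapse each component of the inverse image of $\Gamma$ in $S_G$ to a point, and pull back the complex structure of $C$. The result is a nodal curve $X_G(x)$, on which $G$ acts with quotient $C$. We write $\widetilde X_G(x)$ for its normalization. A \emph{component} will always be a component of the normalization.

The \emph{special points} of $X_G(x)$ are the nodes and the points above $Z$. The stabilizer of a special point is generated by the image of a simple element, and it preserves each branch. All other points have trivial stabilizer. In particular, a common involution fixes every special point and preserves every component. We write $G_D$ for the stabilizer of a component or point $D$.

\begin{lemma}\label{large}
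Let $G_0$ be a level. All large levels $G$ have the following properties, for every $x\in\augteich$.
\begin{enumerate}
\item[(a)] If the branches of a node lie on components $D$ and $D'$, then $[G_D:G_D\cap G_{D'}]\geq6$. If $q\in D$ lies above $Z$, then $[G_D:G_q]\geq6$.
\item[(b)] Two special points of $X_G(x)$ with the same stabilizer have the same image in $X_{G_0}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many multicurves up to the action of $\E$, so we may fix $\Gamma$.

(a) The groups $G_D$ and $G_{D'}$ are the images of two adjacent vertex groups $\pi_D,\pi_{D'}$ of the splitting of $\pi$ along $\Gamma$. Up to conjugacy there are finitely many such pairs. The intersection $\pi_D\cap\pi_{D'}$ is cyclic, so $\pi_D$ contains six elements in different cosets of $\pi_{D'}$. Finitely generated subgroups of $\pi$ are separable \cite{Sco}, so these cosets remain different in all large levels. The same argument applies to a peripheral subgroup of $\pi_D$.

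(b) Two different special points of $X_{G_0}(x)$ correspond to disjoint, non-isotopic simple closed curves $\alpha,\beta$ on the punctured surface with fundamental group $\pi_{G_0}$. Divide $\pi_{G_0}$ by the normal closure of $\alpha^7$. The quotient is a Fuchsian group, or an amalgam or HNN extension of Fuchsian groups over a group of order $7$. So it is residually finite, and $\beta$ has infinite order in it. Thus $\pi_{G_0}$ has a finite quotient in which $\alpha^7=1$ and $\beta^7\neq1$. For large $G$ this is a quotient of $\pi_{G_0}/\pi_G$. The stabilizers of points above our two points meet $\pi_{G_0}/\pi_G$ in conjugates of $\langle\alpha\rangle$ and $\langle\beta\rangle$ respectively. So they are different.
\end{proof}

\begin{definition}
A level $G$ is \emph{good} if it has a common involution, has property (a), and, when $n=0$, satisfies $G\geq H_1(S;\Z/7)$.
\end{definition}

By Proposition \ref{involution} and Lemma \ref{large}, above every level $G$ there is a good level whose common involution is trivial in $G$.

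\subsection{Periods of a stable curve}
Write $X=X_G(x)$, and consider the maps
\[
H_1(S_G;\Q)\longrightarrow H_1(X;\Q)\longleftarrow H_1(\widetilde X;\Q).
\]
The first is surjective and the second injective. The kernel of the first and the cokernel of the second are subquotients of $\bigoplus_{\gamma\in\Gamma}\Q[G/\langle\gamma\rangle]$. By Frobenius reciprocity, $e_G$ kills this module. Hence
\[
H_G=e_GH_1(\widetilde X;\Q),
\]
compatibly with the intersection forms. The right side is a polarized Hodge structure, and we define $\Per_G(x)\in\Sieg_G$ to be the corresponding point. The map $\Per_G$ is $\E$-equivariant. Inner automorphisms act on $H_G$ through $G$, which fixes every $\Per_G(x)$.

Let $A_G(x)$ be the abelian variety $(H_G\otimes\R)/\Lambda_G$ with the complex structure $\Per_G(x)$. The forms in $e_GH^0(X,\omega_X)$ have no residues, again by Frobenius reciprocity. Integrating them gives the \emph{Abel map} $X\to A_G(x)$, which is defined up to translation and induces $e_G$ on homology.

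\subsection{Charts}
We use the following facts from \cite{HK}. The point $x$ has small neighborhoods $\mathcal N$ which are invariant under its stabilizer $\E_x$, and such that $\mathcal N/\E_x$ is open in $\DMC$. The quotient of $\mathcal N$ by the Dehn twists $T_\gamma$, $\gamma\in\Gamma$, is a complex manifold with plumbing coordinates $(s,(t_\gamma)_{\gamma\in\Gamma})$. Here $s$ describes the stratum of $x$, and $T_\gamma$ is the monodromy around $t_\gamma=0$.

Let $k_\gamma$ be the order of $\gamma$ in $G$. Then
\[
U:=\mathcal N/\langle T_\gamma^{k_\gamma}:\gamma\in\Gamma\rangle
\]
is a complex manifold with coordinates $(s,(r_\gamma))$, where $r_\gamma^{k_\gamma}=t_\gamma$. We call it the \emph{$G$-chart} at $x$. The group $\E_x$ acts on $U$ through a finite group, and the invariant germs at the origin form the local ring of $\DMC$ at $x$. Taking roots of the local coordinates at the nodes, we get a flat family $p:\mathcal X\to U$ of curves with an action of $G$. Its fibers are the curves $X_G(x')$ for $x'\in\mathcal N$, and near each node above $\gamma$ it has the equation $\zeta\zeta'=r_\gamma$.

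Charts of this kind, with sufficiently divisible exponents, make $\augteich/\E'$ a compact normal analytic space, finite over $\DMC$, for every subgroup $\E'\subseteq\E$ of finite index. See also \cite{HV}.

\begin{proposition}\label{holomorphic}
On $\mathcal N$, the map $\Per_G$ factors through a holomorphic map $U\to\Sieg_G$. In particular it is continuous on $\augteich$.
\end{proposition}

\begin{proof}
The space $H_G$ is spanned by the projections of cycles in $X$ which avoid a neighborhood of the nodes. These cycles persist in all fibers of $p$. The sheaf $e_Gp_*\omega_{\mathcal X/U}$ is locally free, and its fiber at $x'$ is $e_GH^0(\widetilde X_G(x'),K)$. So $\Per_G$ is given by integrating a local frame of this sheaf over those cycles, and the integrals are holomorphic on $U$.
\end{proof}

\subsection{Changing the level}
Let $G'\geq G$ be nontrivial levels, and let $N$ be the kernel of $G'\to G$. The projection $H_{G'}\to H_G$ identifies $H_G$ with the $N$-invariant summand of $H_{G'}$. This identification respects the Hodge structures, and it respects the intersection forms up to a positive factor. By transfer, the image of $\Lambda_{G'}$ lies between $|N|\Lambda_G$ and $\Lambda_G$.

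We will use Serre's lemma: an automorphism of a polarized abelian variety which is congruent to the identity modulo an integer $m\geq3$ is the identity.

\begin{lemma}\label{descent}
Suppose that $\rho\in\Theta_{G'}$ is congruent to $\varphi\in\E$ modulo $|G'|^2$, and that $\rho\Per_{G'}(x)=\Per_{G'}(y)$. Then $\rho h\rho^{-1}=\varphi(h)$ on $H_{G'}$ for all $h\in G'$. Moreover, $\rho$ induces an element of $\Theta_G$ which takes $\Per_G(x)$ to $\Per_G(y)$ and is congruent to $\varphi$ modulo $|G||G'|$.
\end{lemma}

\begin{proof}
Both $\rho h\rho^{-1}$ and $\varphi(h)$ fix $\Per_{G'}(y)$, and they are congruent modulo $|G'|^2$. So they are equal. Hence $\rho$ normalizes the action of $N$, and acts on $H_G$. Since $\varphi^{-1}\rho-1$ maps $\Lambda_{G'}$ into $|G'|^2\Lambda_{G'}$, it maps $\Lambda_G$ into $|N|^{-1}|G'|^2\Lambda_G=|G||G'|\Lambda_G$.
\end{proof}

\section{Periods as local coordinates}\label{local}

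In this section $G$ is a good level with common involution $z$. Let $D$ be a component of $X_G(x)$. The double cover $D\to\overline D:=D/z$ is branched over the image $B$ of the special points of $D$. It is given by a line bundle $L$ with $L^2=\mathcal O(B)$, and the odd holomorphic forms on $D$ are the sections of $K\otimes L$ on $\overline D$.

\begin{lemma}\label{normal}
The bundle $K\otimes L$ is very ample, and the product map
\[
\Sym^2H^0(\overline D,K\otimes L)\longrightarrow H^0(\overline D,K^2(B))
\]
is surjective.
\end{lemma}

\begin{proof}
If $B\neq\emptyset$, then $|B|\geq6$ by property (a). So $\deg(K\otimes L)\geq2g(\overline D)+1$, and both statements are classical \cite{Mum}.

If $B=\emptyset$, then $n=0$, the curve $C$ is smooth, and $L$ has order $2$. The curve $\overline D$ covers the cover $Y\to C$ with group $Q=(\Z/7)^{2g}$. We claim that $Y$, and therefore $\overline D$, has gonality at least $6$.

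Suppose that $f$ is a nonconstant function on $Y$ of degree $d\leq5$. If $\C(f)$ is not $Q$-invariant, then together with a conjugate it generates a larger field. By the Castelnuovo--Severi inequality, this field has genus at most $16<g(Y)$. So $d=4$, and by the same inequality the field has index $2$ and genus at most $1$. It is $Q$-invariant, since two such subfields would force $g(Y)\leq5$. In either case $Q$ preserves a subfield of index at most $5$ and genus at most $1$. It acts faithfully there, because it is a $7$-group. But $(\Z/7)^4$ does not act faithfully on a curve of genus at most $1$. This proves the claim.

If $K\otimes L$ were not very ample, $L$ would be a difference of two effective divisors of degree $2$, and the gonality would be at most $4$. The Clifford index of $\overline D$ is at least its gonality minus $3$ \cite{CM}, hence at least $3$. By \cite[Theorem 1]{GL}, a very ample bundle of degree at least $2g(\overline D)+1-\mathrm{Cliff}(\overline D)$ is normally generated. This applies to $K\otimes L$.
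\end{proof}

\begin{corollary}\label{birational}
A biholomorphism between connected open subsets of $D$ which preserves every odd holomorphic form is the identity. Consequently, the Abel map is birational from $D$ onto its image.
\end{corollary}

\begin{proof}
Ratios of odd forms separate the points of $\overline D$. So the map is the identity or $z$, and $z$ does not preserve odd forms. If the Abel map had degree greater than $1$ on $D$, a local exchange of two sheets would preserve all odd forms.
\end{proof}

\begin{proposition}\label{immersion}
For a good level $G$, the map $\Per_G$ is an immersion at the origin of every $G$-chart.
\end{proposition}

\begin{proof}
Let $\alpha,\beta$ be odd sections of $p_*\omega_{\mathcal X/U}$, and let $\xi$ be a tangent vector to $U$. Differentiate the cohomology class of $\alpha$ along $\xi$, and let $Q_\xi(\alpha,\beta)$ be the cup product of the result with $\beta$. This is a holomorphic $1$-form in $\xi$, and it vanishes on the kernel of $d\Per_G$. On a smooth fiber, Rauch's formula expresses it as a constant times the pairing of $\alpha\beta$ with the Kodaira--Spencer class of $\xi$. For vectors tangent to the stratum of $x$, the same formula applies to $\widetilde X_G(x)$.

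The Kodaira--Spencer class of $r_\gamma\,\partial/\partial r_\gamma$ is represented by the vector field $\zeta\,\partial/\partial\zeta$ on the annuli $\zeta\zeta'=r_\gamma$. Up to a nonzero constant, its pairing with $\alpha\beta$ is the sum over these annuli of the constant Laurent coefficient of $\alpha\beta/(d\zeta/\zeta)^2$. Near a node $q$ the involution is $(\zeta,\zeta')\mapsto(-\zeta,-\zeta')$. Therefore
\[
\alpha=(a_q\zeta+a_q'\zeta'+\cdots)\frac{d\zeta}{\zeta},\qquad
\beta=(b_q\zeta+b_q'\zeta'+\cdots)\frac{d\zeta}{\zeta},
\]
where the omitted terms have degree at least $3$. On the central fiber, $a_q$ and $-a_q'$ are the values of $\alpha$ on the two branches. The constant coefficient is $(a_qb_q'+a_q'b_q)r_\gamma+O(r_\gamma^2)$. Dividing by $r_\gamma$, we find that at the origin
\begin{equation}\label{derivative}
Q_{\partial/\partial r_\gamma}(\alpha,\beta)=c\sum_{q\text{ above }\gamma}(a_qb_q'+a_q'b_q),\qquad c\neq0.
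\end{equation}

Now let $\xi=\xi_0+\sum\xi_\gamma\,\partial/\partial r_\gamma$ lie in the kernel of $d\Per_G$ at the origin, with $\xi_0$ tangent to the stratum. Take a node $q$ above $\gamma$, with branches on $D$ and $D'$. By property (a), $D\neq D'$, and the set $N$ of nodes joining $D$ to $D'$ has at least six disjoint translates under $G_D$. So $|N|<\deg L$, and $H^1(\overline D,K\otimes L(-N))=0$. Thus some odd form $\alpha$ supported on $D$ vanishes at all points of $N$ except $q$. Choose an odd form $\beta$ supported on $D'$ which does not vanish at $q$. Then $\alpha\beta=0$ on $\widetilde X_G(x)$, so $Q_{\xi_0}(\alpha,\beta)=0$. Only the node $q$ contributes to the sums (\ref{derivative}). Hence $\xi_\gamma=0$.

So $\xi=\xi_0$. By Lemma \ref{normal}, the deformation of each pointed curve $(\overline D,B)$ induced by $\xi_0$ is trivial. This deformation is pulled back from a pointed component of $C$, and pullback is injective. Hence $\xi_0=0$.
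\end{proof}

\section{Hodge classes in a tower of surfaces}\label{tower}

This section is independent of the previous ones. Let $A=V/\Lambda$ be an abelian variety. For a space $Y$ with a map to $A$, and a positive integer $M$, set
\[
\widehat Y:=Y\times_AV,\qquad Y_M:=\widehat Y/M\Lambda.
\]
These covers of $Y$ may be disconnected.

Let $D$ and $D'$ be compact connected Riemann surfaces, each with a holomorphic involution $\sigma$. Let $u:D\to A$ and $v:D'\to A$ be $\sigma$-invariant holomorphic maps. The involutions act on $\widehat D$ and $\widehat D'$ through the first factor. We assume that
\begin{equation}\label{connected}
\sigma\text{ preserves every connected component of }\widehat D\text{ and of }\widehat D'.
\end{equation}
Odd parts are taken with respect to $\sigma$. On the real homology of a compact Riemann surface, we write $J$ for the complex structure, and $\|\cdot\|$ for the norm dual to the $L^2$ norm on harmonic forms.

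\begin{proposition}\label{stein}
Suppose that for infinitely many $M$ there is a nonzero bilinear form $s_M$ on $H_1(D_M;\R)^-\times H_1(D'_M;\R)^-$ such that
\begin{enumerate}
\item $s_M(\lambda a,\lambda b)=s_M(a,b)$ for all $\lambda\in\Lambda$,
\item $s_M(Ja,Jb)=s_M(a,b)$,
\item $s_M(a,b)\in\frac12\Z$ when $a$ and $b$ are integral, and
\item $|s_M(a,b)|\leq\|a\|\,\|b\|$.
\end{enumerate}
Then the map $w:D\times D'\to A$ given by $w(p,p')=u(p)-v(p')$ is not finite.
\end{proposition}

\begin{proof}
Set $W=D\times D'$, and suppose that $w$ is finite. The spaces $\widehat W$ and $W_M$ are the quotients of $\widehat D\times\widehat D'$ and $D_M\times D'_M$ by the diagonal action of $\Lambda$. On these surfaces, odd will mean odd for both involutions. By (1) and (2), $s_M$ is an odd cohomology class of type $(1,1)$ on $W_M$.

\smallskip
\noindent{\bf Step 1. The homology of the tower.}
Let $R=\Q[\Lambda]$. For a triangulation lifted from $D/\sigma$, the odd chains of $\widehat D$ form a complex $C_2\to C_1\to C_0$ of finitely generated free $R$-modules. By (\ref{connected}), $C_1\to C_0$ is surjective. So $H_0(D;\C_\chi)^-=0$ for every character $\chi:\Lambda\to\C^*$. By Poincar\'e duality, $H_2(D;\C_\chi)^-=0$ for every $\chi$ as well. Thus $C_2\to C_1$ is injective modulo every maximal ideal of $R$, and so it is split injective. The complex is therefore homotopy equivalent to a projective module placed in degree $1$.

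The same holds for $D'$. Taking the tensor product, the odd chain complex of $\widehat W$ is homotopy equivalent to a finitely generated projective module $P$ placed in degree $2$. This module has generators $c_1,\dots,c_m$ which are images of products $a\times b$ of odd integral cycles in $\widehat D$ and $\widehat D'$. We draw three conclusions.
\begin{itemize}
\item The images of the cycles $\lambda c_i$ span $H_2(W_M;\Q)^-$.
\item We have $H^2_c(\widehat W;\Q)^-=\Hom_R(P,R)$. This is the space of linear forms $P\to\Q$ which vanish on all but finitely many $\lambda c_i$.
\item We have $H^i(W;\C_\chi)^-=0$ for all $\chi$ and all $i\neq2$.
\end{itemize}

\smallskip
\noindent{\bf Step 2. Passing to the limit.}
Fix a cycle $b$ in $\widehat D'$ and a compact neighborhood of it. The translates of this neighborhood by $\Lambda/M\Lambda$ overlap in $D'_M$ with multiplicity bounded independently of $M$. By the mean value inequality, every harmonic $1$-form $\theta$ on $D'_M$ satisfies
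\[
\sum_{\lambda\in\Lambda/M\Lambda}\Bigl|\int_{\lambda b}\theta\Bigr|^2\leq C\|\theta\|_{L^2}^2,
\]
with $C$ independent of $M$. The same inequality on $D_M$ shows that a fixed cycle $a$ in $\widehat D$ has bounded norm in $H_1(D_M;\R)$. By (4), the linear form $s_M(a,\cdot)$ is then given by a harmonic form of bounded norm. Hence the function
\[
\Lambda/M\Lambda\longrightarrow\tfrac12\Z^m,\qquad\lambda\longmapsto\bigl(s_M(\lambda c_i)\bigr)_{i},
\]
has bounded $\ell^2$ norm. Its values lie in a lattice, by (3). So it takes values in a fixed finite set, and its support has bounded cardinality. The support is not empty, because $s_M\neq0$.

Pass to a subsequence, and number the points of the support. We can arrange that their number and the values at them do not depend on $M$. We can also arrange that the difference of any two of them is either the class of a fixed element of $\Lambda$, or \emph{tends to infinity}, meaning that it eventually avoids the image of each finite subset of $\Lambda$. The first alternative divides the support into clusters. Choose a point $\lambda_{j,M}$ in the $j$-th cluster, and set
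\[
\xi_j(\lambda c_i):=\lim_{M\to\infty}s_M\bigl((\lambda_{j,M}+\lambda)c_i\bigr).
\]
These sequences are eventually constant. Every linear relation among the $\lambda c_i$ passes to the limit, and only finitely many of the limits are nonzero. So $\xi_j$ is a nonzero class in $H^2_c(\widehat W;\Q)^-$. For large $M$,
\begin{equation}\label{clusters}
s_M=\sum_j\lambda_{j,M}\cdot\mathrm{tr}\,\xi_j,
\end{equation}
where $\mathrm{tr}:H^2_c(\widehat W)\to H^2(W_M)$ is summation over the fibers. Indeed, the two sides agree on all the $\lambda c_i$.

\smallskip
\noindent{\bf Step 3. Pairing with automorphic forms.}
For $\chi\in\mathbb T:=\Hom(\Lambda,\C^*)$, let $F_\chi$ be the space of odd holomorphic $2$-forms $\omega$ on $\widehat W$ with $\lambda^*\omega=\chi(\lambda)\omega$. Thus $F_\chi=H^0(A,\mathcal F\otimes L_\chi)$, where $\mathcal F=(w_*K_W)^-$ and $L_\chi$ is the flat line bundle defined by $\chi$. Since $w$ is finite,
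\[
H^i(A,\mathcal F\otimes L_\chi)=H^i(W,K_W\otimes w^*L_\chi)^-.
\]
As a holomorphic bundle, $L_\chi$ is also defined by a unitary character $\chi_0$. By Hodge theory, the right side is a summand of $H^{2+i}(W;\C_{\chi_0})^-$. So Step 1 gives
\begin{equation}\label{vanishing}
H^i(A,\mathcal F\otimes L)=0\quad\text{for all }i>0\text{ and all }L\in\mathrm{Pic}^0(A).
\end{equation}
In particular, the $F_\chi$ form a holomorphic vector bundle $F$ on $\mathbb T$. The rule $\omega\mapsto\int_{\widehat W}\xi_j\wedge\omega$ defines a holomorphic section $f_j$ of the dual bundle.

If $\chi^M=1$, the forms in $F_\chi$ descend to $W_M$. There they pair to zero with $s_M$, which has type $(1,1)$. By (\ref{clusters}),
\[
\sum_j\chi(\lambda_{j,M})f_j(\chi)=0\quad\text{whenever }\chi^M=1.
\]
Choose a continuous Hermitian metric on $F^*$. Take the inner product of this equation with $\chi(\lambda_{1,M})f_1(\chi)$, and average over the $\chi$ with $\chi^M=1$. The term $j=1$ tends to the integral of $|f_1|^2$ over the torus of unitary characters. Every other term is the average of $\chi(\lambda_{j,M}-\lambda_{1,M})$ times a fixed continuous function on that torus. Since $\lambda_{j,M}-\lambda_{1,M}$ tends to infinity, such an average is eventually zero when the function is a trigonometric polynomial. By uniform approximation, it tends to zero in general. Hence $f_1$ vanishes at all unitary characters. Being holomorphic, it vanishes on $\mathbb T$.

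\smallskip
\noindent{\bf Step 4. The contradiction.}
By a theorem of G. Pareschi and M. Popa \cite[Proposition 2.13]{PP}, a coherent sheaf satisfying (\ref{vanishing}) is continuously globally generated. In particular, there are finitely many $L_i\in\mathrm{Pic}^0(A)$ for which the evaluation map
\[
\bigoplus_iH^0(A,\mathcal F\otimes L_i)\otimes L_i^{-1}\longrightarrow\mathcal F
\]
is surjective. So the pullback of $\mathcal F$ to $V$ is generated by finitely many forms $\omega_i\in F_{\chi_i}$. Let $\widehat w:\widehat W\to V$ be the projection. By Cartan's Theorem B, every odd holomorphic $2$-form on $\widehat W$ can be written
\[
\omega=\sum_i(h_i\circ\widehat w)\,\omega_i,\qquad h_i\in\mathcal O(V).
\]
If $h_i=e^\ell$ with $\ell$ linear, then $(h_i\circ\widehat w)\omega_i$ belongs to $F_{\chi_ie^\ell}$, and so it pairs to zero with $\xi_1$. Exponentials span a dense subspace of $\mathcal O(V)$, and $\xi_1$ has compact support. Hence $\int\xi_1\wedge\omega=0$ for every odd holomorphic $2$-form $\omega$.

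But $\widehat W$ is finite over $V$, so it is a Stein manifold. Every class in $H^2(\widehat W;\C)^-$ is therefore represented by an odd holomorphic $2$-form. By Poincar\'e duality, $\xi_1=0$. This contradicts Step 2.
\end{proof}

\section{Recovering a stable curve}\label{recover}

\begin{proposition}\label{pointwise}
Let $G_0$ be a nontrivial level, and let $x,y\in\augteich$. Suppose that for every level $G\geq G_0$ we are given $\rho_G\in\Theta_G$ with $\rho_G\Per_G(x)=\Per_G(y)$. Then there is an element $\varphi\in\E$ with $\varphi x=y$ which agrees on $H_{G_0}$ with one of the $\rho_G$.
\end{proposition}

\begin{proof}
\noindent{\bf Step 1. A tower of levels.}
Choose a good level $G'\geq G_0$ with property (b) of Lemma \ref{large}. Then choose a good level $G''\geq G'$ whose common involution $\sigma$ is trivial in $G'$. Set $\Lambda=\Lambda_{G'}$, and consider the $\E$-equivariant surjection
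\[
\pi_{G'}\longrightarrow H_1(S_{G'};\Z)\longrightarrow\Lambda.
\]
If $\gamma$ is simple and $\gamma^j\in\pi_{G'}$, then the image of $\gamma^j$ in $\Lambda$ is fixed by $\gamma$. So this image is zero.

For $M$ prime to $|G''|$, let $G(M)$ be the level whose kernel consists of the elements of $\pi_{G''}$ which map into $M\Lambda$. Then
\[
\ker\bigl(G(M)\to G'\bigr)=\ker(G''\to G')\times\Lambda/M\Lambda,
\]
and by the preceding remark $(\sigma,0)$ is a common involution of $G(M)$. We call it $\sigma$ again.

Write $\rho_M=\rho_{G(M)}$, and let $\varphi_M\in\E$ be congruent to it. By Lemma \ref{descent}, $\rho_M$ induces an isomorphism $\psi:A_{G'}(x)\to A_{G'}(y)$ of polarized abelian varieties, with $\psi\equiv\varphi_M$ on $\Lambda/M\Lambda$. There are only finitely many such isomorphisms. We keep an infinite set of $M$ for which $\psi$ is the same, and for which the automorphism $\theta$ of $G'$ induced by $\varphi_M$ is the same.

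Put $A=A_{G'}(y)$, $X=\widetilde X_{G''}(x)$ and $Y=\widetilde X_{G''}(y)$. Let $v:Y\to A$ be the projection to $X_{G'}(y)$ followed by the Abel map. Let $u:X\to A$ be the corresponding map for $x$, followed by $\psi$. Both maps are $\sigma$-invariant. In the notation of Section \ref{tower},
\[
X_M=\widetilde X_{G(M)}(x),\qquad Y_M=\widetilde X_{G(M)}(y).
\]
By Lemma \ref{descent}, $\rho_M$ commutes with $\sigma$, and conjugates $\lambda\in\Lambda/M\Lambda\subset G(M)$ to $\varphi_M(\lambda)=\psi(\lambda)$. So it restricts to an isomorphism of polarized Hodge structures
\[
\rho_M:H_1(X_M;\Q)^-\longrightarrow H_1(Y_M;\Q)^-
\]
which commutes with the translations by the lattice of $A$.

\smallskip
\noindent{\bf Step 2. The components.}
Let $D\subseteq X$ and $D'\subseteq Y$ be components. We check condition (\ref{connected}) for $D$; the case of $D'$ is the same. If $\sigma$ has a fixed point on $D$, it fixes all points of $\widehat D$ above it. Otherwise $D$ is the whole unbranched cover $S_{G''}$. A suitable power of a simple loop then lifts to a path from a point $p$ to $\sigma p$. By Step 1, the image of this path in $A$ is a contractible loop. In both cases (\ref{connected}) follows.

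For $a\in H_1(D_M;\R)^-$ and $b\in H_1(D'_M;\R)^-$, let $s_M(a,b)$ be the intersection number of $\rho_Ma$ and $b$. Conditions (1), (2) and (4) of Proposition \ref{stein} hold by Step 1. For (3), let $a$ and $b$ be integral. Then $a\in\Lambda_{G(M)}$, so $\rho_Ma=e_{G(M)}c$ for an integral cycle $c$ on $S_{G(M)}$. If $\tilde b$ is an integral cycle on $S_{G(M)}$ representing $b$, then the element of $H_{G(M)}$ corresponding to $b$ is $\frac12(\tilde b-\sigma\tilde b)$. So $s_M(a,b)=\frac12\,c\cdot(\tilde b-\sigma\tilde b)\in\frac12\Z$.

Fix $D$. By Lemma \ref{normal} it has nonzero odd forms, so $H_1(D_M;\R)^-\neq0$. As $\rho_M$ is injective, there is a component $D'$ such that $s_M\neq0$ for infinitely many $M$. By Proposition \ref{stein}, the map $u-v$ is constant on an irreducible curve in $D\times D'$. Neither $u$ nor $v$ is constant on a component, so this curve dominates both factors. Hence $u(D)$ is a translate of $v(D')$.

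By Corollary \ref{birational}, the normalizations of $u(D)$ and $v(D')$ are components of $X_{G'}(x)$ and $X_{G'}(y)$. Letting $D$ vary, we obtain a map
\[
f:\widetilde X_{G'}(x)\longrightarrow\widetilde X_{G'}(y)
\]
which takes each component isomorphically onto a component, and which satisfies $f^*\alpha=\psi^*\alpha$ for all $\alpha\in e_{G'}H^0(\widetilde X_{G'}(y),K)$.

This identity determines $f$. Indeed, it applies to the forms which are supported on one component and are odd for the common involution of $G'$. These forms determine the image of each component, and by Corollary \ref{birational} they determine the map on it. By this uniqueness, the map constructed from $\psi^{-1}$ is inverse to $f$. Since $\psi h=\theta(h)\psi$ for $h\in G'$, uniqueness also gives $fh=\theta(h)f$.

\smallskip
\noindent{\bf Step 3. The nodes and marked points.}
The automorphism $\theta$ preserves the kernel of $G'\to G_0$. So $f$ descends to an isomorphism $f_0:\widetilde X_{G_0}(x)\to\widetilde X_{G_0}(y)$. At level $G'$, the special points are exactly the points with nontrivial stabilizer, so $f$ preserves them.

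The two branches of a node of $X_{G'}(x)$ have the same stabilizer, and hence so do their images under $f$. By property (b), these images lie above one point of $X_{G_0}(y)$. The same holds for $f^{-1}$. So $f_0$ is an isomorphism of nodal curves $X_{G_0}(x)\to X_{G_0}(y)$.

The stabilizers of the points above a given $m\in Z$ are the conjugates of the group generated by a loop around $m$. These conjugates are permuted by $\theta$, because our mapping classes are pure. So if $q$ lies above $m$, then $f(q)$ has the same stabilizer as some point above $m$. By property (b), $f(q)$ lies above $m$.

\smallskip
\noindent{\bf Step 4. The mapping class.}
Replace the nodes by annuli. Outside the annuli, $f_0$ gives a $\theta$-equivariant homeomorphism, which acts by rotations on the boundary circles. Extend it over one annulus in each $G_0$-orbit by interpolating between the two rotations. This extension is equivariant for the stabilizer of the annulus, which acts by rotations. So it can be carried to the other annuli by $G_0$.

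We obtain a $\theta$-equivariant homeomorphism of $S_{G_0}$. It covers a mapping class which takes $x$ to $y$. Lifting it to the universal cover of $S-Z$ gives an element $\varphi\in\E$. On $H_{G_0}$ this element acts as $f_{0*}$, which is the map induced by $\rho_M$.
\end{proof}

\section{The main theorem}\label{main}

The first assertion of the theorem in the introduction is Proposition \ref{holomorphic}. We now prove the second. For a level $G$, let $\Theta_G^0\subseteq\Theta_G$ and $\E_G\subseteq\E$ be the subgroups which act trivially on $\Lambda_G/|G|^2\Lambda_G$.

\begin{theorem}\label{torelli}
For all large levels $G$, the holomorphic map $\DMC\to\Theta_G\backslash\Sieg_G$ induced by $\Per_G$ is a closed embedding.
\end{theorem}

\begin{proof}
Fix a good level $G_0$.

\smallskip
\noindent{\bf Step 1. The choice of level.}
For $G\geq G_0$, consider the pairs $(x,y)$ such that $\Per_G(y)\in\Theta_G^0\Per_G(x)$. Let $R_G$ be the image of this set in $(\augteich/\E_{G_0})^2$. It is a closed analytic subset, being the image under a finite map of the fiber product of $\augteich/\E_G$ with itself over $\Theta_G^0\backslash\Sieg_G$. By Lemma \ref{descent}, $R_{G'}\subseteq R_G$ when $G'\geq G$.

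Suppose that the class of $(x,y)$ belongs to every $R_G$. Then for every $G\geq G_0$ some $\rho_G\in\Theta_G$ takes $\Per_G(x)$ to $\Per_G(y)$ and induces an element of $\Theta^0_{G_0}$. By Proposition \ref{pointwise}, $y=\varphi x$ with $\varphi\in\E_{G_0}$. So the intersection of the $R_G$ is the diagonal.

Closed analytic subsets of a compact analytic space satisfy the descending chain condition, and the levels form a directed set. Hence $R_G$ is the diagonal for all large $G$. Fix such a $G$.

\smallskip
\noindent{\bf Step 2. Injectivity.}
Let $\rho\in\Theta_G$ take $\Per_G(x)$ to $\Per_G(y)$. We claim that some $\varphi\in\E$ takes $x$ to $y$ and agrees with $\rho$ on $H_{G_0}$. After moving $y$ by an element of $\E$, we may assume that $\rho\in\Theta_G^0$. By Step 1, $y=\varphi x$ with $\varphi\in\E_{G_0}$. On $H_{G_0}$, the element $\varphi^{-1}\rho$ fixes $\Per_{G_0}(x)$ and is congruent to the identity modulo $|G_0|^2$. By Serre's lemma it is the identity. This proves the claim. In particular, our map is injective.

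\smallskip
\noindent{\bf Step 3. Local rings.}
A germ of function on $\DMC$ at $x$ is an $\E_x$-invariant germ $h$ on the $G_0$-chart. By Proposition \ref{immersion}, $h=\tilde h\circ\Per_{G_0}$ for some germ $\tilde h$ on $\Sieg_{G_0}$. The group $\E_x$ acts on $\Sieg_{G_0}$ through a finite group. After averaging, we may assume that $\tilde h$ is $\E_x$-invariant.

Write $H_G\otimes\R=V_0\oplus V_1$, where $V_0$ corresponds to $H_{G_0}$ and $V_1$ is its orthogonal complement. Give both the complex structure $\Per_G(x)$. The bounded realization of $\Sieg_G$ centered at $\Per_G(x)$ is a domain in $\Sym^2(V_0\oplus V_1)$. The projection $\mathrm{pr}$ onto $\Sym^2V_0$ satisfies $\mathrm{pr}\circ\Per_G=\Per_{G_0}$.

The stabilizer of $\Per_G(x)$ in $\Theta_G$ acts linearly in these coordinates, and it preserves $V_0$ and $V_1$ by Lemma \ref{descent}. By Step 2 with $y=x$, it acts on $V_0$ through elements of $\E_x$. So it fixes $\tilde h\circ\mathrm{pr}$, which is therefore a germ on $\Theta_G\backslash\Sieg_G$. This germ pulls back to $h$.

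Thus the map is injective, and surjective on local rings. Since $\DMC$ is compact, it is a closed embedding.
\end{proof}

\begin{corollary}\label{cor}
Let $G$ be a good level, and let $\mathcal K$ be the kernel of $\E\to\Sp(\Lambda_G)$.
\begin{enumerate}
\item The quotient $\augteich/\mathcal K$ is a Stein manifold, properly immersed in the bounded symmetric domain $\Sieg_G$. The group $\E/\mathcal K$ acts on it properly discontinuously, with quotient $\DMC$.
\item The finite cover $\augteich/\E_G$ of $\DMC$ is a projective manifold, and it carries an abelian scheme whose classifying map is finite. It has only finitely many points over each finitely generated field of definition.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The twist $T_\gamma^{k_\gamma}$ lifts to the product of the twists about the components of the inverse image of $\gamma$ in $S_G$. This product acts trivially on $H_G$, so $T_\gamma^{k_\gamma}$ lies in the image of $\mathcal K$. By Proposition \ref{immersion}, $\mathcal K\cap\E_x$ acts trivially on a small $G$-chart at $x$. So the $G$-charts are charts of $\augteich/\mathcal K$, and $\Per_G$ is an immersion on this manifold. It is equivariant for the group $\E/\mathcal K$, which acts cocompactly on the source and properly discontinuously on the target. Hence it is proper, and so finite. A space finite over a Stein manifold is Stein.

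(2) The group $\Theta_G^0$ acts freely on $\Sieg_G$, and the quotient is a quasi-projective fine moduli space of polarized abelian varieties with level structure. By (1), $\augteich/\E_G$ is a compact manifold, finite over this quotient. This gives the first assertion.

The second follows as for compact Shimura varieties \cite{Ull}. After enlarging the field, spread out the variety and the abelian scheme over a normal finitely generated ring. By properness, the fiber at a rational point has good reduction at all primes of height one. By G. Faltings's theorem \cite{Fal}, there are finitely many abelian varieties of a given dimension with this property. Each has, up to isomorphism, finitely many polarizations and level structures of the given type. Since the classifying map is finite, the result follows.
\end{proof}

\end{document}
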